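\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\wconv}{\overline{\operatorname{conv}}^{\,w^*}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Approximation by $C^1$-smooth norms in arbitrary Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 46B03; Secondary 46B20, 46B26, 46T20}
\keywords{Fr\'echet smooth norm, approximation of norms, LUR norm, Asplund space, Baire category, three-space problem}

\begin{abstract}
We show that if a real Banach space admits a $C^1$-smooth norm, then each of its equivalent norms is a limit, uniformly on bounded sets, of $C^1$-smooth norms. In fact, the norms that are both $C^1$-smooth and locally uniformly rotund are residual. This happens exactly when the space is Asplund and has a locally uniformly rotund renorming.

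This settles the case $k=1$ of the problem of approximation by $C^k$-smooth norms, as well as the three-space problem for Fr\'echet smooth renormings.
\end{abstract}

\maketitle

\section{Introduction}

A smooth norm on a Banach space is usually obtained by a construction tailored to that space, and it is not evident that it carries any information about the other norms. The smooth approximation problem asks whether it does. Suppose that $X$ admits a $C^k$-smooth norm. Given an equivalent norm $p$ and $\varepsilon>0$, can one find a $C^k$-smooth norm $q$ with $p\le q\le(1+\varepsilon)p$? (All our spaces are real, norms are tacitly equivalent to the given one, and smoothness is meant away from the origin.)

For separable spaces the answer is positive for every $k$, by a theorem of H\'ajek and Talponen \cite{HT}. H\'ajek and Russo \cite{HR} then showed that the precision can be prescribed along the tails of a Schauder basis. Among nonseparable spaces, positive answers were obtained for $c_0(\Gamma)$ by Bible and Smith \cite{BS}, and for certain sequence spaces and $C(K)$ spaces by Smith and Troyanski \cite{ST}.

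As is stressed in \cite{HR}, the general problem was open already for $k=1$. The known method requires a locally uniformly rotund (LUR) dual norm on $X^*$. Under this hypothesis, Fabian, Zaj\'\i\v cek and Zizler \cite{FZZ} proved that the norms with LUR dual are residual, and such norms are $C^1$-smooth. The same hypothesis appears in the recent work \cite{CHLY} on the approximation of convex bodies. It is strictly stronger than the existence of a $C^1$-smooth norm: Talagrand \cite{Ta} constructed a $C^1$-smooth norm on $C[0,\omega_1]$, whose dual does not even admit a strictly convex dual norm. H\'ajek and Proch\'azka \cite{HP} built a norm on $C[0,\alpha]$ which is both $C^1$-smooth and LUR, and they pointed out that neither the density nor the residuality of $C^1$-smooth norms was known there. The standard reference for this circle of questions is \cite{DGZ}.

\medskip

Our main result solves the problem for $k=1$, with no further assumption on the space. We write $\cN(X)$ for the set of equivalent norms on $X$, with the topology of uniform convergence on bounded sets. This is a Baire space.

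\begin{thm}\label{thm:main}
For a Banach space $X$, the following are equivalent:
\begin{enumerate}
\item[(i)] $X$ admits a $C^1$-smooth norm;
\item[(ii)] $X$ is an Asplund space and admits an LUR norm;
\item[(iii)] the norms that are simultaneously $C^1$-smooth and LUR form a residual subset of $\cN(X)$.
\end{enumerate}
In particular, if \textup{(i)} holds, then for every $p\in\cN(X)$ and $\varepsilon>0$ there is a $C^1$-smooth LUR norm $q$ with $p\le q\le(1+\varepsilon)p$.
\end{thm}

The heart of the theorem is the implication (ii)$\Rightarrow$(iii). No smooth norm is assumed in (ii), so this is an existence theorem as well as an approximation theorem. For spaces of continuous functions on trees, the equivalence of (i) and (ii) was found by Haydon \cite{Ha1}, through a combinatorial description of both properties. Since the two conditions in (ii) are stable under extensions, we also obtain the following.

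\begin{cor}\label{cor:three}
Let $Y$ be a closed subspace of a Banach space $X$. If $Y$ and $X/Y$ admit $C^1$-smooth norms, then so does $X$.
\end{cor}

Both statements are proved in Section 2, along the following lines. A norm is smooth at $x$ as soon as its dual is suitably rotund near the face determined by $x$. We cannot hope for one convex function on $X^*$ that supplies this rotundity for all faces. We therefore use a family of convex functions, which depend on the point $x$ and on the norm itself. Lemma \ref{lem:main} shows that an LUR norm \emph{on $X$} allows us to insert such a family into a single norm, provided that the dependence is Lipschitz. A suitable family is then extracted from a transfinite fragmentation of the dual ball. Finally, in order to apply this under (i), we need an LUR norm. Its existence was proved by Haydon \cite{Ha2} when $X^*$ has a dual LUR norm, and by Molt\'o, Orihuela, Troyanski and Valdivia (see \cite{MOTV}) when the dual of the smooth norm is G\^ateaux smooth. We include a complete argument in the generality that we require.

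Section 3 contains a G\^ateaux version of the theorem and an extension of the result of \cite{HR}.

\section{Proof of the main result}

Let $(X,\|\cdot\|)$ be a nonzero Banach space, with unit ball $B_X$, unit sphere $S_X$ and dual unit ball $B^*$. Unless stated otherwise, distances and diameters refer to $\|\cdot\|$ and its dual norm. Recall that $\|\cdot\|$ is LUR if $x,x_n\in S_X$ and $\|x+x_n\|\to2$ imply $x_n\to x$. The topology of $\cN(X)$ is given by the metric
\[
d(p,q):=\sup_{x\in B_X}|p(x)-q(x)|,
\]
and it does not change if $\|\cdot\|$ is replaced by an equivalent norm. We shall mostly work in the open set
\[
\cN_1:=\Big\{p\in\cN(X):\sup_{x\in B_X}p(x)<1\Big\}.
\]

For $p\in\cN(X)$, $x\in X$ and $\delta\ge0$, put
\[
B_p^*:=\{f\in X^*:f\le p\},\qquad S_p(x,\delta):=\{f\in B_p^*:f(x)\ge p(x)-\delta\}.
\]
These sets are nonempty, convex and $w^*$-compact, and they lie in $B^*$ if $p\in\cN_1$. By \v Smulyan's criterion \cite[Section I.1]{DGZ}, $p$ is Fr\'echet differentiable at $x\neq0$ if and only if $\diam S_p(x,\delta)\to0$ as $\delta\to0$, and it is G\^ateaux differentiable at $x$ if and only if $S_p(x,0)$ is a singleton. A norm that is Fr\'echet differentiable away from the origin is $C^1$-smooth.

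\begin{fact}\label{fact:slices}
If $p,q\in\cN_1$, $x,y\in S_X$ and $\tau:=2d(p,q)+2\|x-y\|$, then
\[
S_p(x,\delta)\subseteq S_q(y,\delta+\tau)+d(p,q)B^*\qquad\text{for all }\delta\ge0.
\]
\end{fact}

\begin{proof}
The separation theorem gives $B_p^*\subseteq B_q^*+d(p,q)B^*$. Given $f\in S_p(x,\delta)$, choose $g\in B_q^*$ with $\|f-g\|\le d(p,q)$. Then
\[
g(y)\ge f(x)-\tau/2\ge p(x)-\delta-\tau/2\ge q(y)-\delta-\tau.\qedhere
\]
\end{proof}

For a convex function $\varphi$ on $B^*$ and $f,g\in B^*$, we write
\[
\Delta\varphi(f,g):=\frac{\varphi(f)+\varphi(g)}2-\varphi\Big(\frac{f+g}2\Big)\ge0.
\]
Our main lemma says that, for a generic norm, the members of a prescribed family of convex functions are almost affine on all the corresponding thin slices. The use of Baire category follows \cite{FZZ}. The device of adding a small multiple of a second family of functions under a supremum is inspired by Deville's lemma \cite[Lemma VII.1.1]{DGZ}.

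\begin{lem}\label{lem:main}
Assume that $\|\cdot\|$ is LUR. For $p\in\cN_1$ and $x\in S_X$, let $\theta_{p,x}:B^*\to[0,1]$ be convex and $w^*$-lower semicontinuous. Suppose that
\begin{equation}\label{eq:lip}
|\theta_{p,x}(f)-\theta_{q,y}(g)|\le d(p,q)+\|x-y\|+\|f-g\|
\end{equation}
for all values of the variables. Then there is a residual subset $\cG$ of $\cN_1$ such that, for every $p\in\cG$ and every $x\in S_X$,
\[
\lim_{\delta\to0}\ \sup\big\{\Delta\theta_{p,x}(f,g):f,g\in S_p(x,\delta)\big\}=0.
\]
\end{lem}

\begin{proof}
Replacing $\theta_{p,x}(f)$ by $\frac12\big(\theta_{p,x}(f)+\theta_{p,-x}(-f)\big)$ preserves the hypotheses, and the new $\Delta\theta_{p,x}$ is at least half of the old one. So we may assume that
\begin{equation}\label{eq:sym}
\theta_{p,-x}(-f)=\theta_{p,x}(f).
\end{equation}

Let $\Pi:=\{(a,u)\in S_X\times B^*:u(a)=1\}$. For $\sigma\in(0,1)$ and $n\ge1$, set
\[
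A(\sigma,n):=\big\{x\in S_X:\ \|a-x\|\le\sigma\text{ whenever }(a,u)\in\Pi\text{ and }u(x)>1-1/n\big\}.
\]
If $(a,u)\in\Pi$ and $u(x)>1-1/n$, then $\|a+x\|>2-1/n$. As the norm is LUR, it follows that $\bigcup_nA(\sigma,n)=S_X$ for each $\sigma$.

Consider the norms $r\in\cN_1$ for which there is $\delta>0$ such that
\begin{equation}\label{eq:good}
\Delta\theta_{r,x}(g_1,g_2)\le12\sigma\qquad\text{for all }x\in A(\sigma,n)\text{ and }g_1,g_2\in S_r(x,\delta),
\end{equation}
and let $\cO(\sigma,n)$ be the interior of the set of these norms. We shall prove that $\cO(\sigma,n)$ is dense in $\cN_1$. Then $\cG:=\bigcap_{m\ge2,\,n\ge1}\cO(1/m,n)$ is as required.

\medskip

Fix $\sigma$, $n$ and $p\in\cN_1$, and let $c\in(0,\sigma)$ be any number with $c+\sup_{B_X}p<1$. Define
\[
E:=\Big\{f+c\Big(1-\frac{\theta_{p,a}(f)}n\Big)u:\ f\in B_p^*,\ (a,u)\in\Pi\Big\},\qquad q(x):=\sup_{e\in E}e(x).
\]
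The set $E$ is symmetric by \eqref{eq:sym}, and $q\le p+c\|\cdot\|$. For $x\in S_X$, consider the concave, $w^*$-upper semicontinuous function
\[
F_x(f):=f(x)+c\Big(1-\frac{\theta_{p,x}(f)}n\Big),\qquad f\in B_p^*.
\]
Choosing $a=x$ in the definition of $E$, we see that
\begin{equation}\label{eq:below}
F_x(f)\le q(x)\qquad\text{for all }f\in B_p^*.
\end{equation}
In particular $p\le q$. Thus $q\in\cN_1$, $d(p,q)\le c$ and $B_q^*=\wconv E$. Since $c$ is arbitrarily small, it is enough to show that $q\in\cO(\sigma,n)$.

Put $\eta:=c\sigma/n$ and fix $x\in A(\sigma,n)$. We claim that for each $e\in B_q^*$ there is $f\in B_p^*$ such that
\begin{equation}\label{eq:claim}
\|e-f\|\le c\qquad\text{and}\qquad e(x)\le F_x(f)+\eta.
\end{equation}
The pairs $(e,f)\in X^*\times B_p^*$ satisfying \eqref{eq:claim} form a convex $w^*$-compact set. Its first projection is again convex and $w^*$-compact, so it suffices to consider an element $e=f+c(1-\theta_{p,a}(f)/n)u$ of $E$. We use this same $f$. The factor $1-\theta_{p,a}(f)/n$ belongs to $[0,1]$, which gives the first inequality. If $\|a-x\|\le\sigma$, then by \eqref{eq:lip}
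\[
\Big(1-\frac{\theta_{p,a}(f)}n\Big)u(x)\le1-\frac{\theta_{p,a}(f)}n\le1-\frac{\theta_{p,x}(f)}n+\frac\sigma n.
\]
If $\|a-x\|>\sigma$, then $u(x)\le1-1/n$ because $x\in A(\sigma,n)$, and so
\[
\Big(1-\frac{\theta_{p,a}(f)}n\Big)u(x)\le1-\frac1n\le1-\frac{\theta_{p,x}(f)}n.
\]
In both cases the second inequality follows, and the claim is proved.

Now let $r\in\cN_1$ satisfy $d(r,q)<\eta$, and let $g_1,g_2\in S_r(x,\eta)$. By Fact \ref{fact:slices}, there are $e_i\in S_q(x,3\eta)$ with $\|g_i-e_i\|\le\eta$. The claim provides $f_i\in B_p^*$ with $\|e_i-f_i\|\le c$ and $F_x(f_i)\ge q(x)-4\eta$. By \eqref{eq:below},
\begin{align*}
q(x)\ge F_x\Big(\frac{f_1+f_2}2\Big)&=\frac{F_x(f_1)+F_x(f_2)}2+\frac cn\,\Delta\theta_{p,x}(f_1,f_2)\\
&\ge q(x)-4\eta+\frac cn\,\Delta\theta_{p,x}(f_1,f_2).
\end{align*}
Hence $\Delta\theta_{p,x}(f_1,f_2)\le4\sigma$. The numbers $d(p,r)$ and $\|f_i-g_i\|$ are at most $c+\eta\le2\sigma$, so \eqref{eq:lip} yields
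\[
\Delta\theta_{r,x}(g_1,g_2)\le\Delta\theta_{p,x}(f_1,f_2)+8\sigma\le12\sigma.
\]
As $\eta$ does not depend on $x$, every such $r$ satisfies \eqref{eq:good} with $\delta=\eta$. Thus $q\in\cO(\sigma,n)$.
\end{proof}

We next construct the functions to which the lemma will be applied.

\begin{defn}
A \emph{chain} is a decreasing transfinite sequence $(K_\alpha)_{\alpha\le\mu}$ of $w^*$-compact sets such that $K_0=B^*$, $K_\mu=\emptyset$, and $K_\lambda=\bigcap_{\alpha<\lambda}K_\alpha$ for each limit ordinal $\lambda\le\mu$.
\end{defn}

By compactness, if a $w^*$-compact set meets $B^*$, then there is a last $\alpha<\mu$ for which it meets $K_\alpha$. We shall use this index to single out a part of the face $S_p(x,0)$. The idea is reminiscent of Talagrand's norm \cite{Ta}, which exploits the last ordinal where a function attains its supremum. The index is very unstable under perturbations of $p$ and $x$. However, it is monotone with respect to the set, and averaging will turn this monotonicity into the estimate \eqref{eq:lip}.

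\begin{lem}\label{lem:chain}
Assume that $\|\cdot\|$ is LUR and let $(K_\alpha)_{\alpha\le\mu}$ be a chain. Then there is a residual subset $\cG$ of $\cN_1$ with the following property. For every $p\in\cG$ and $x\in S_X$ there is $\alpha<\mu$ such that
\begin{enumerate}
\item[(a)] $\lim_{\delta\to0}\diam S_p(x,\delta)\le\diam(K_\alpha\setminus K_{\alpha+1})$;
\item[(b)] all extreme points of $S_p(x,0)$ belong to $K_\alpha\setminus K_{\alpha+1}$.
\end{enumerate}
\end{lem}

\begin{proof}
For $p\in\cN_1$, $x\in S_X$ and $s,t\ge0$, define
\begin{align*}
T_{p,x}(t)&:=S_p(x,t)+tB^*,\\
\alpha_{p,x}(s)&:=\max\{\alpha:K_\alpha\cap T_{p,x}(s)\neq\emptyset\},\\
C_{p,x}(s,t)&:=\wconv\big(K_{\alpha_{p,x}(s)}\cap T_{p,x}(t)\big)\subseteq B^*.
\end{align*}
The sets $T_{p,x}(t)$ are $w^*$-compact and increase with $t$, and
\[
\bigcap_{t>0}T_{p,x}(t)=T_{p,x}(0)=S_p(x,0).
\]
With the convention $\dist(f,\emptyset):=2$, put for $f\in B^*$
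\[
h_{p,x}(s,t,f):=\dist\big(f,C_{p,x}(s,t)\big)^2,\qquad
\theta_{p,x}(f):=\frac1{16}\int_0^1\!\!\int_0^1h_{p,x}(s,t,f)\,ds\,dt.
\]

We check the hypotheses of Lemma \ref{lem:main}. The function $h_{p,x}$ takes values in $[0,4]$. In the variable $f$ it is convex, $4$-Lipschitz and $w^*$-lower semicontinuous. It is nondecreasing in $s$ and nonincreasing in $t$, so its upper and lower Darboux sums on the grid of mesh $1/m$ differ by at most $8/m$. Thus the integral exists and is the limit of Riemann sums, uniformly in $f$. Consequently $\theta_{p,x}:B^*\to[0,1]$ is convex, $1$-Lipschitz and $w^*$-lower semicontinuous.

Let $(q,y)$ be a second pair and $\tau:=2d(p,q)+2\|x-y\|$. Fact \ref{fact:slices} gives
\[
T_{p,x}(t)\subseteq T_{q,y}(t+\tau)\qquad\text{and}\qquad T_{q,y}(s)\subseteq T_{p,x}(s+\tau).
\]
The second inclusion implies $\alpha_{q,y}(s)\le\alpha_{p,x}(s+\tau)$. Together with the first, this shows that $C_{p,x}(s+\tau,t)\subseteq C_{q,y}(s,t+\tau)$, whence
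\[
h_{q,y}(s,t+\tau,f)\le h_{p,x}(s+\tau,t,f).
\]
Shifting one variable by $\tau$ changes the integral over the unit square by at most $4\tau$. Therefore $\theta_{q,y}(f)\le\theta_{p,x}(f)+\tau/2$, and \eqref{eq:lip} follows by symmetry.

\medskip

Let $\cG$ be given by Lemma \ref{lem:main}. Fix $p\in\cG$ and $x\in S_X$, and write $D:=S_p(x,0)$ and $\alpha:=\alpha_{p,x}(0)$. Since $K_{\alpha+1}\cap D=\emptyset$, compactness gives $t_0\in(0,1]$ with $K_{\alpha+1}\cap T_{p,x}(t_0)=\emptyset$. So for $0\le s\le t_0$ we have $\alpha_{p,x}(s)=\alpha$ and
\[
C_{p,x}(s,t)=C_t:=\wconv\big(K_\alpha\cap T_{p,x}(t)\big).
\]
Pick $g\in K_\alpha\cap D$. It belongs to every $C_t$, so $\dist(\frac{f+g}2,C_t)\le\frac12\dist(f,C_t)$ for $f\in B^*$. Hence
\[
\Delta\big(\dist(\cdot,C_t)^2\big)(f,g)\ge\tfrac14\dist(f,C_t)^2.
\]
For $0<t\le t_0$, we integrate over $[0,t_0]\times[0,t]$ and use that the sets $C_t$ increase. The rest of the square gives a nonnegative contribution, by convexity. We obtain
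\[
\Delta\theta_{p,x}(f,g)\ge\frac{t_0t}{64}\dist(f,C_t)^2.
\]
Since $p\in\cG$ and $g\in S_p(x,\delta)$ for all $\delta$, it follows that
\begin{equation}\label{eq:close}
\lim_{\delta\to0}\ \sup\{\dist(f,C_t):f\in S_p(x,\delta)\}=0\qquad\text{for }0<t\le t_0.
\end{equation}

The set $C_{t_0}$ is the $w^*$-closed convex hull of a subset of $K_\alpha\setminus K_{\alpha+1}$, and taking this hull does not increase the diameter. Thus \eqref{eq:close} proves (a).

By \eqref{eq:close} we also have $D\subseteq C_t$ for $0<t\le t_0$. Hence, for each $z\in X$,
\[
\max_{f\in D}f(z)\le\inf_{0<t\le t_0}\ \max_{f\in K_\alpha\cap T_{p,x}(t)}f(z)=\max_{f\in K_\alpha\cap D}f(z),
\]
where the equality holds by compactness. So $D=\wconv(K_\alpha\cap D)$. By Milman's theorem, the extreme points of $D$ lie in $K_\alpha\cap D\subseteq K_\alpha\setminus K_{\alpha+1}$, which is (b).
\end{proof}

Part (b) will be needed only in Section 3. Recall that a metric $\rho$ on $B^*$ \emph{fragments} $(B^*,w^*)$ if every nonempty subset of $B^*$ has nonempty relatively $w^*$-open subsets of arbitrarily small $\rho$-diameter. In that case, for each $\varepsilon>0$ there is a chain all of whose differences $K_\alpha\setminus K_{\alpha+1}$ have $\rho$-diameter at most $\varepsilon$. Indeed, one removes such a relatively open set at each successor step, until nothing is left. By a theorem of Namioka and Phelps \cite{NP}, $X$ is Asplund if and only if the norm metric fragments $(B^*,w^*)$.

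\begin{prop}\label{prop:residual}
If $X$ is an Asplund space that admits an LUR norm, then the $C^1$-smooth norms are residual in $\cN(X)$.
\end{prop}

\begin{proof}
We may assume that $\|\cdot\|$ is LUR. For each $m\ge1$, take a chain whose differences have diameter at most $1/m$, and let $\cG_m$ be given by Lemma \ref{lem:chain}. By (a) and \v Smulyan's criterion, every $p\in\bigcap_m\cG_m$ is Fr\'echet differentiable at each point of $S_X$. So the $C^1$-smooth norms are residual in $\cN_1$. The maps $p\mapsto jp$ are homeomorphisms of $\cN(X)$ that preserve smoothness, and the open sets $j\cN_1$ ($j\ge1$) cover $\cN(X)$. The conclusion follows.
\end{proof}

It remains to supply the LUR norm when only a smooth norm is given. We rely on the following theorem of Molt\'o, Orihuela and Troyanski \cite{MOT} (see also \cite{Ra} and \cite{MOTV}).

\begin{fact}\label{fact:MOT}
A Banach space admits an LUR norm if and only if, for every $\varepsilon>0$, it is a countable union of sets $A$ with the following property: each $x\in A$ belongs to an open half-space $H$ such that $\diam(A\cap H)\le\varepsilon$.
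\end{fact}

The next notion comes from \cite{MOTV}. The two lemmas after it adapt arguments of that theory concerning products of such maps and duality mappings.

\begin{defn}
A map $\Phi$ from $X$ into a set is \emph{slicely constant} on $A\subseteq X$ if for every $x\in A$ there is a continuous affine function $u:X\to\mathbb R$ such that $u(x)>0$ and $u(y)\le0$ for all $y\in A$ with $\Phi(y)\neq\Phi(x)$. It is \emph{$\sigma$-slicely constant} if $X$ is a countable union of sets on which $\Phi$ is slicely constant.
\end{defn}

The first property passes to subsets of $A$. The second is preserved if we translate the variable, or if we follow $\Phi$ by an arbitrary map. We shall also need to let the value of one such map select the next one.

\begin{lem}\label{lem:compose}
Let $\Phi:X\to I$ and $\Psi_i:X\to I'$ \textup{(}$i\in I$\textup{)} be $\sigma$-slicely constant. Then so is the map $\Theta(x):=\big(\Phi(x),\Psi_{\Phi(x)}(x)\big)$.
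\end{lem}

\begin{proof}
Write $X=\bigcup_jA_j=\bigcup_lA_{i,l}$, where $\Phi$ is slicely constant on $A_j$ and $\Psi_i$ is slicely constant on $A_{i,l}$. It suffices to decompose each of the countably many bounded sets
\[
A:=\{x\in A_j:\ x\in A_{\Phi(x),l},\ \|x\|\le m\}.
\]
For $i\in I$, let $U_i$ be the set of continuous affine functions $u$ with $|u|\le1$ on $A$ and $u\le0$ on $A\setminus\Phi^{-1}(i)$. For $x\in A$ put
\[
\gamma(x):=\sup\{u(x):u\in U_{\Phi(x)}\}\in(0,1].
\]
Since $A\cap\Phi^{-1}(i)\subseteq A_{i,l}$, we can also choose a continuous affine function $v_x$ such that $|v_x|\le1$ on $A$, $v_x(x)>0$, and $v_x(y)\le0$ whenever $y\in A$, $\Phi(y)=\Phi(x)$ and $\Theta(y)\ne\Theta(x)$.

The set $A$ is a countable union of sets $A'$, for each of which there is $\delta>0$ with
\[
\gamma(x)\ge\delta,\qquad v_x(x)\ge2\delta,\qquad|\gamma(x)-\gamma(y)|\le\delta^2\qquad(x,y\in A').
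\]
Given $x\in A'$, pick $u\in U_{\Phi(x)}$ with $u(x)>\gamma(x)-\delta^2$, and set
\[
w:=u+\delta v_x-\gamma(x)-\delta^2.
\]
Then $w(x)>0$. Let $y\in A'$ satisfy $\Theta(y)\neq\Theta(x)$. If $\Phi(y)\ne\Phi(x)$, then $w(y)\le\delta-\gamma(x)\le0$. If $\Phi(y)=\Phi(x)$, then $u(y)\le\gamma(y)$ and $v_x(y)\le0$, so again $w(y)\le0$. Hence $\Theta$ is slicely constant on $A'$.
\end{proof}

If $\|\cdot\|$ is $C^1$-smooth, we denote by $J(x)$ its derivative at $x\neq0$. The well-ordering below is used as in Stone's proof that metric spaces are paracompact.

\begin{lem}\label{lem:direction}
If $\|\cdot\|$ is $C^1$-smooth, then there is a $\sigma$-slicely constant map $N:X\to S_X$ such that $\langle J(x),N(x)\rangle>1/2$ for all $x\neq0$.
\end{lem}

\begin{proof}
Well-order $S_X$. For $x\ne0$, let $N(x)$ be the first $v\in S_X$ with $\langle J(x),v\rangle>1/2$, and choose $N(0)$ arbitrarily. For positive integers $m,l,j$, let $A$ be the set of those $x\neq0$ for which
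\[
\langle J(x),N(x)\rangle>\frac12+\frac1m,\qquad\diam S_{\|\cdot\|}\Big(x,\frac2l\Big)\le\frac1m,\qquad\frac{j-1}l<\|x\|\le\frac jl.
\]
By \v Smulyan's criterion, these countably many sets cover $X\setminus\{0\}$.

For $x\in A$, the affine function $u:=J(x)-\|x\|+1/l$ is positive at $x$. If $y\in A$ and $u(y)>0$, then $\langle J(x),y\rangle>\|y\|-2/l$, and therefore $\|J(x)-J(y)\|\le1/m$. It follows that $\langle J(y),N(x)\rangle>1/2$ and $\langle J(x),N(y)\rangle>1/2$. By minimality, $N(x)=N(y)$. So $N$ is slicely constant on $A$.
\end{proof}

\begin{prop}\label{prop:LUR}
If $\|\cdot\|$ is $C^1$-smooth, then $X$ admits an LUR norm.
\end{prop}

\begin{proof}
Let $\cV$ be the smallest family of maps $X\to X$ that contains the zero map, is closed under rational linear combinations, and contains $x\mapsto N(x-V(x))$ whenever it contains $V$. This family is countable. Its members are $\sigma$-slicely constant, by Lemma \ref{lem:compose}. Indeed, for a combination of $V$ and $V'$ we take $\Phi=V$ and $\Psi_z=V'$, while for the last operation we take $\Phi=V$ and $\Psi_z=N(\cdot-z)$, where $z\in X$.

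Fix $x\in X$. We claim that $x$ belongs to the closed linear subspace
\[
Y:=\overline{\{V(x):V\in\cV\}}.
\]
Otherwise $y\mapsto\|x-y\|$ is a positive $C^1$-smooth function on $Y$, and Ekeland's variational principle gives $y\in Y$ with $\|J(x-y)|_Y\|\le1/4$. By continuity of $J$, there is $V\in\cV$ with $\|J(x-V(x))|_Y\|<1/2$. But $N(x-V(x))$ is a unit vector of $Y$ at which $J(x-V(x))$ exceeds $1/2$. This contradiction proves the claim.

Let $\varepsilon>0$. For each $V\in\cV$, write $X=\bigcup_jA_{V,j}$ with $V$ slicely constant on $A_{V,j}$. By the claim, $X$ is covered by the countably many sets
\[
A:=\{x\in A_{V,j}:\|x-V(x)\|\le\varepsilon/2\}.
\]
Each $x\in A$ lies in an open half-space $H$ such that $V$ is constant on $A\cap H$, and then $\diam(A\cap H)\le\varepsilon$. We conclude by Fact \ref{fact:MOT}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A space with a $C^1$-smooth norm is Asplund \cite[Section II.5]{DGZ}, so (i)$\Rightarrow$(ii) follows from Proposition \ref{prop:LUR}. Assume (ii). The $C^1$-smooth norms are residual by Proposition \ref{prop:residual}. The LUR norms are residual in every space that admits one (\cite{FZZ}; see \cite[Section II.4]{DGZ}). Intersecting the two sets gives (iii).

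Finally, $\cN(X)$ is open in the complete metric space of continuous seminorms, so its residual subsets are dense. This gives (iii)$\Rightarrow$(i). It also gives the last assertion, by approximating the norm $(1+\varepsilon/2)p$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:three}]
By Theorem \ref{thm:main}, both $Y$ and $X/Y$ are Asplund and admit LUR norms. Each of these properties passes from $Y$ and $X/Y$ to $X$: the first by \cite{NP}, the second by a theorem of Godefroy, Troyanski, Whitfield and Zizler \cite{GTWZ}. So $X$ satisfies (ii), and hence (i).
\end{proof}

\section{Final remarks}

Lemma \ref{lem:chain} applies to any chain, so the method is not confined to Asplund spaces. Among the spaces with an LUR norm, it gives a complete picture for G\^ateaux smoothness too.

\begin{thm}
Let $X$ be a Banach space that admits an LUR norm. The following are equivalent:
\begin{enumerate}
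\item[(i)] $X$ admits a G\^ateaux smooth norm;
\item[(ii)] $(B^*,w^*)$ is fragmented by some metric;
\item[(iii)] the norms that are simultaneously G\^ateaux smooth and LUR form a residual subset of $\cN(X)$.
\end{enumerate}
\end{thm}

\begin{proof}
The implication (i)$\Rightarrow$(ii) holds in every Banach space, by a theorem of Ribarska \cite{Ri}, and (iii)$\Rightarrow$(i) is clear. Condition (ii) passes to multiples and subsets of $B^*$, so in proving (ii)$\Rightarrow$(iii) we may assume that $\|\cdot\|$ is LUR.

Let $\rho$ fragment $(B^*,w^*)$. For each $m\ge1$, apply Lemma \ref{lem:chain} to a chain whose differences have $\rho$-diameter at most $1/m$, obtaining a set $\cG_m$. If $p\in\bigcap_m\cG_m$ and $x\in S_X$, then by (b) the set $S_p(x,0)$ has at most one extreme point. By the Krein--Milman theorem it is a singleton, so $p$ is G\^ateaux smooth. We pass from $\cN_1$ to $\cN(X)$ as in Proposition \ref{prop:residual}, and we intersect with the residual set of LUR norms.
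\end{proof}

Theorem \ref{thm:main} also removes the separability and the basis from the case $k=1$ of the main result of \cite{HR}. The gluing used below is the standard one, as in \cite{HR}.

\begin{prop}
Let $(X,\|\cdot\|)$ be a Banach space that admits a $C^1$-smooth norm. Let $X=Y_0\supseteq Y_1\supseteq\cdots$ be closed subspaces with $\bigcap_nY_n=\{0\}$, and let $\varepsilon_n>0$. Then there is a $C^1$-smooth norm $r$ such that, for every $n\ge0$,
\[
\|x\|\le r(x)\le(1+\varepsilon_n)\|x\|\qquad\text{for }x\in Y_n.
\]
\end{prop}

\begin{proof}
Choose $c_j>0$ with $\sum_{j>n}c_j\le\varepsilon_n$ for all $n\ge0$. The continuous seminorm $w:=\sum_{j\ge1}c_j\dist(\cdot,Y_j)$ vanishes only at the origin, and $w\le\varepsilon_n\|\cdot\|$ on $Y_n$. By Theorem \ref{thm:main}, there are $C^1$-smooth norms $p_j$ ($j\ge1$) such that
\[
(1-4^{-j})\|\cdot\|+2^{-j}w\le p_j\le\|\cdot\|+2^{-j}w.
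\]
Take convex $C^\infty$-smooth functions $\varphi_j:[0,\infty)\to[0,\infty)$ that vanish on $[0,1]$ and satisfy $\varphi_j(1+4^{-j})=1$. The function $G:=\sum_j\varphi_j\circ p_j$ is even, convex and lower semicontinuous.

Since $p_j\to\|\cdot\|$ uniformly on $B_X$, the sum is locally finite in the open unit ball, and $G$ is $C^1$-smooth there. If $\|x\|\ge1$, then $p_j(x)\ge1+4^{-j}$ for all large $j$, so $G(x)=\infty$. If $\|x\|+w(x)\le1$, then $G(x)=0$. Thus $\{G\le1\}$ is a closed subset of the open unit ball, and its Minkowski functional $r$ satisfies $\|\cdot\|\le r\le\|\cdot\|+w$. Where $r(x)=1$ we have $G(x)=1$, and $G'(x)x\ge1$ by convexity. The Implicit Function Theorem shows that $r$ is $C^1$-smooth.
\end{proof}

This proof gives a $C^k$-smooth norm in any space where $C^k$-smooth norms are dense. In view of \cite{HT}, the theorem of \cite{HR} therefore holds for every $k$ with a Markushevich basis in place of the Schauder basis. This answers the question at the end of that paper.

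For $k\ge2$ we have not been able to settle the approximation problem in general. A category argument cannot do it. Indeed, a space with a norm that is both LUR and $C^2$-smooth is superreflexive \cite[Proposition V.1.3]{DGZ}, so on $c_0$ the $C^2$-smooth norms are dense but meagre.

\begin{thebibliography}{99}

\bibitem{BS} V. Bible and R. J. Smith, \emph{Smooth and polyhedral approximation in Banach spaces}, J. Math. Anal. Appl. \textbf{435} (2016), 1262--1272.

\bibitem{CHLY} L. Cheng, W. He, C. Liu and Z. Yu, \emph{On strengthened versions of Klee's convex body problem in Banach spaces}, preprint (2026), arXiv:2606.07370.

\bibitem{DGZ} R. Deville, G. Godefroy and V. Zizler, \emph{Smoothness and renormings in Banach spaces}, Pitman Monographs and Surveys in Pure and Applied Mathematics 64, Longman, Harlow, 1993.

\bibitem{FZZ} M. Fabian, L. Zaj\'\i\v cek and V. Zizler, \emph{On residuality of the set of rotund norms on a Banach space}, Math. Ann. \textbf{258} (1982), 349--351.

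\bibitem{GTWZ} G. Godefroy, S. Troyanski, J. Whitfield and V. Zizler, \emph{Three-space problem for locally uniformly rotund renormings of Banach spaces}, Proc. Amer. Math. Soc. \textbf{94} (1985), 647--652.

\bibitem{HP} P. H\'ajek and A. Proch\'azka, \emph{$C^k$-smooth approximations of LUR norms}, Trans. Amer. Math. Soc. \textbf{366} (2014), 1973--1992.

\bibitem{HR} P. H\'ajek and T. Russo, \emph{Some remarks on smooth renormings of Banach spaces}, J. Math. Anal. Appl. \textbf{455} (2017), 1272--1284.

\bibitem{HT} P. H\'ajek and J. Talponen, \emph{Smooth approximations of norms in separable Banach spaces}, Q. J. Math. \textbf{65} (2014), 957--969.

\bibitem{Ha1} R. Haydon, \emph{Trees in renorming theory}, Proc. London Math. Soc. \textbf{78} (1999), 541--584.

\bibitem{Ha2} R. Haydon, \emph{Locally uniformly convex norms in Banach spaces and their duals}, J. Funct. Anal. \textbf{254} (2008), 2023--2039.

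\bibitem{MOT} A. Molt\'o, J. Orihuela and S. Troyanski, \emph{Locally uniformly rotund renorming and fragmentability}, Proc. London Math. Soc. \textbf{75} (1997), 619--640.

\bibitem{MOTV} A. Molt\'o, J. Orihuela, S. Troyanski and M. Valdivia, \emph{A nonlinear transfer technique for renorming}, Lecture Notes in Mathematics 1951, Springer, Berlin, 2009.

\bibitem{NP} I. Namioka and R. R. Phelps, \emph{Banach spaces which are Asplund spaces}, Duke Math. J. \textbf{42} (1975), 735--750.

\bibitem{Ra} M. Raja, \emph{On locally uniformly rotund norms}, Mathematika \textbf{46} (1999), 343--358.

\bibitem{Ri} N. K. Ribarska, \emph{The dual of a G\^ateaux smooth Banach space is weak star fragmentable}, Proc. Amer. Math. Soc. \textbf{114} (1992), 1003--1008.

\bibitem{ST} R. J. Smith and S. Troyanski, \emph{Approximation of norms on Banach spaces}, arXiv:1804.05660.

\bibitem{Ta} M. Talagrand, \emph{Renormages de quelques $C(K)$}, Israel J. Math. \textbf{54} (1986), 327--334.

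\end{thebibliography}

\end{document}
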